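\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\small

\title{\bf The isotropic position and the optimal reverse Brunn--Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize We show that if each of $K,L\subset\R^n$ is a dilate of an isotropic convex body or of the polar of one, then
$|K+L|^{1/n}\ls |K|^{1/n}+|L|^{1/n}+C(|K||L|)^{1/2n}$. The order of the last term is optimal. The proof is deterministic, and it yields the reverse Santal\'o inequality and the existence of $M$-ellipsoids as special cases. We also show that the isotropic position is an $\alpha$-regular $M$-position for all $\alpha<2$, with optimal entropy estimates.
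\end{abstract}

\section{Introduction}

Throughout, $\langle\cdot,\cdot\rangle$ is the scalar product of $\R^n$, $\|\cdot\|_2$ is its norm, $B_2^n$ is the unit ball and $|\cdot|$ stands for volume. For a convex body $K$, let $\Cov(K)$ be the covariance matrix of the uniform probability measure on $K$. We call $K$ isotropic if its barycenter is the origin and $\Cov(K)=I$. This differs by a dilation from the convention $|K|=1$. We rescale the Euclidean ball and the polar body $K^\circ$ as follows:
\begin{equation}
D:=\sqrt n\,B_2^n,\qquad K^\sharp:=m_nK^\circ,\quad\hbox{where}\quad m_n:=\sqrt{(n+1)(n+2)}.
\end{equation}
The class $\I$ consists of all isotropic convex bodies $K$ in $\R^n$ together with the bodies $K^\sharp$. No symmetry is assumed.

\medskip

Giannopoulos, Paouris and Vritsiou \cite{GPV} used the isotropic position to give new proofs of three theorems: the reverse Santal\'o inequality, the existence of $M$-ellipsoids and the reverse Brunn--Minkowski inequality. Our aim is to prove an inequality of optimal order which contains all three, and to answer a question from their paper. We begin with what is known about each theorem.

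The reverse Santal\'o inequality of Bourgain and Milman \cite{BM} says that $(|K||K^\circ|)^{1/n}\gr c/n$. Kuperberg \cite{Kup} obtained a good explicit constant, and the sharp constants conjectured by Mahler have been announced in \cite{OAI}. We neither use nor improve these values.

Milman \cite{Mil} proved that every symmetric convex body has a position in which its covering numbers with respect to the ball of the same volume are at most $e^{Cn}$. For two bodies in such an $M$-position one has
\begin{equation}\label{milman}
|K+L|^{1/n}\ls C\bigl(|K|^{1/n}+|L|^{1/n}\bigr).
\end{equation}
By the solution of the slicing problem \cite{KL}, the isotropic position is an $M$-position. For symmetric bodies and each $\alpha<2$, Pisier \cite{Pis} found an $\alpha$-regular $M$-position: the logarithms of the covering numbers at scale $t\gr1$ are at most $c(\alpha)n/t^\alpha$. After work of Vritsiou \cite{Vr} and of Bizeul and Klartag \cite{BK} on the non-symmetric case, Paouris and Pathak \cite{PP} obtained the optimal bound $Cn\log(2t)/t^2$ for all convex bodies and their polars. They work in an extension of Bobkov's maximal Gaussian measure position.

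Inequality (\ref{milman}) loses a factor $C^n$ in volume, however small one of the summands is. Regular positions reduce this loss. If $|K|=|L|$ and both bodies are in the position of \cite{PP}, then $\log N(K,uL)\ls Cn\log(2u)/u$ for $u\gr1$, where $N(\cdot,\cdot)$ is the covering number. Since $|L+\eps K|\ls N(K,uL)(1+\eps u)^n|L|$, optimizing in $u$ gives
\begin{equation}\label{bycovering}
|L+\eps K|^{1/n}\ls\bigl(1+C\sqrt{\eps\log(2/\eps)}\bigr)|L|^{1/n},\qquad 0<\eps\ls1.
\end{equation}
This is the best bound that we can extract from the literature. This argument cannot remove the logarithm, because the estimate for $N(K,uL)$ is attained by the cross-polytope and the cube \cite{Sch}.

\medskip

In Section 3 we determine the correct order by a different method.

\begin{theorem}\label{main}
Let $T_1,T_2\in\I$, let $0<\eps\ls1$, and let $S$ be a linear map with $\|S\|_{\op}\ls\eps$. Then
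\begin{equation}\label{maineq}
|T_2+S(T_1)|^{1/n}\ls\bigl(1+C\min\{\sqrt\eps,n\eps\}\bigr)|T_2|^{1/n},
\end{equation}
where $C>0$ is an absolute constant. In particular, any two convex bodies with $\Cov(K)\ls\eps^2\Cov(L)$ satisfy $|K+L|^{1/n}\ls(1+C\sqrt\eps)|L|^{1/n}$.
\end{theorem}

Up to the value of $C$, the bound (\ref{maineq}) is attained for every $n$ and every $\eps$. Moreover, no other notion of position that is invariant under orthogonal maps gives a better order (Proposition \ref{optimal}).

The case $\eps=1$ already contains the three theorems of \cite{GPV}. Indeed, it gives $|T_1|\ls C^n|T_2|$ for all $T_1,T_2\in\I$. Since $\sqrt{n+2}\,B_2^n\in\I$, we get
\begin{equation}\label{volumes}
|T|^{1/n}\simeq|T+D|^{1/n}\simeq1\qquad\hbox{for all }T\in\I.
\end{equation}
Taking $T=K$ and $T=K^\sharp$ we obtain $(|K||K^\circ|)^{1/n}\simeq1/n$ for isotropic, hence for all centered, $K$. We also obtain that $D$ is an $M$-ellipsoid for both bodies up to a bounded dilation, and (\ref{milman}) follows. Small values of $\eps$ give the following stronger statements.

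\begin{theorem}\label{consequences}
There is an absolute constant $C>0$ with the following properties.

{\rm (i)} If $K$ and $L$ are dilates of members of $\I$, then
\begin{equation}\label{deficit}
|K+L|^{1/n}\ls|K|^{1/n}+|L|^{1/n}+C\bigl(|K||L|\bigr)^{1/2n}.
\end{equation}

{\rm (ii)} If $K,L$ are convex bodies with $\Cov(K)\ls\Cov(L)$, then their mixed volumes satisfy
\begin{equation}\label{mixed}
V(K[k],L[n-k])\ls C^k\binom nk|L|,\qquad 1\ls k\ls n.
\end{equation}

{\rm (iii)} If $T\in\I$ and $0<\eps\ls1$, then $|T+\eps D|^{1/n}\ls(1+C\eps^{2/3})|T|^{1/n}$.
\end{theorem}

For $K=-L$, inequality (\ref{mixed}) with $C=1$ is Godbersen's conjecture, proved by Kotrbat\'y and Mouamine \cite{KoM}. Thus, up to the factor $C^k$, only the covariance matrix of $-L$ matters. The exponent $2/3$ in (iii) is attained by the cube. We have not found the best constant in (\ref{deficit}). A simplex and its reflection show that it is at least $2$, and we do not know whether $|K+L|^{1/2n}\ls|K|^{1/2n}+|L|^{1/2n}$ for all dilates of isotropic bodies.

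As in \cite{GPV} and in Klartag's work \cite{Kl}, our tool is the logarithmic Laplace transform. There one uses the determinant of its Hessian; here we count the eigenvalues that are far from $1$. This count is controlled by a third moment estimate of Letwin \cite{Let}, which adapts an argument of Chen and Klartag \cite{CK}. It is the only recent result on which we rely, and it is stated in Section 2. The slicing theorem is part of (\ref{volumes}) and is not used as an input; other short proofs of it appear in \cite{Br,KL2,KiM}.

\medskip

In Section 4 we take up the question, raised in \cite{GPV}, of whether the isotropic position is $\alpha$-regular for some $\alpha\gr1$. The mean norm and mean width estimates of Bizeul and Klartag \cite{BK} and Bizeul \cite{Biz} give the entropy bound $Cn\log(2n)/t^2$, which depends on the dimension. We replace $\log (2n)$ by $\log (2t)$. Below, $\gamma_n$ is the standard Gaussian measure.

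\begin{theorem}\label{regular}
Let $K$ be an isotropic convex body in $\R^n$. For every $t\gr1$,
\begin{equation}\label{entropy}
\max\bigl\{N(K,tD),N(D,tK),N(K^\sharp,tD),N(D,tK^\sharp)\bigr\}\ls\exp\Bigl(\frac{Cn\log(2t)}{t^2}\Bigr)
\end{equation}
and
\begin{equation}\label{gaussian}
\min\bigl\{\gamma_n(tK),\gamma_n(tK^\sharp)\bigr\}\gr\exp\bigl(-Cne^{-ct^2}\bigr),
\end{equation}
where $C,c>0$ are absolute constants.
\end{theorem}

In view of (\ref{volumes}), the isotropic position is therefore $\alpha$-regular for all $\alpha<2$ at once, with $c(\alpha)\ls C/(2-\alpha)$. The cross-polytope attains (\ref{entropy}) for $t\ls c\sqrt n$, by \cite{Sch}. Estimate (\ref{gaussian}) is a reverse Santal\'o inequality at every scale: the case $t=1$ implies the Bourgain--Milman inequality, and the cube shows that the dependence on $t$ has the right form. The existence of \emph{some} position satisfying (\ref{entropy}) is the theorem of \cite{PP}, whose scheme we follow. What is new in Theorem \ref{regular} is that the isotropic position has this property.

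\section{Tools from the theory of isotropic measures}

\noindent{\bf 2.1. Notation and standard facts}. We write $h_T$ for the support function of $T$ and $\|\cdot\|_T$ for its Minkowski functional. The Legendre transform of $\Phi$ is $\Phi^*(z)=\sup_\xi(\langle z,\xi\rangle-\Phi(\xi))$. Symmetric matrices are ordered as quadratic forms. The letters $c,C,C_1,\ldots$ denote positive absolute constants, not necessarily the same at each occurrence, and $a\simeq b$ means $ca\ls b\ls Ca$.

An isotropic convex body satisfies $B_2^n\subseteq K\subseteq(n+1)B_2^n$ (see \cite{KLS}). Hence
\begin{equation}\label{radii}
B_2^n\subseteq T\subseteq3nB_2^n\qquad\hbox{for all }T\in\I.
\end{equation}
For a compact set $L$ put $w(L)=\E h_L(G)$, where $G$ has law $\gamma_n$. Sudakov's inequality and its dual (see \cite{AGM}) state that, for $r>0$,
\begin{equation}\label{sudakov}
\log N(L,rB_2^n)\ls Cw(L)^2/r^2,\qquad\log N(B_2^n,rL^\circ)\ls Cw(L)^2/r^2.
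\end{equation}
In the second inequality $L$ is a symmetric convex body.

\medskip

\noindent{\bf 2.2. Third moments and the logarithmic Laplace transform}. A random vector is isotropic if it has mean zero and identity covariance. The next result is established in \cite[proof of Theorem 1.1]{Let}; a proof is also given in \cite[Appendix A]{Biz}.

\begin{theorem}[Letwin]\label{third}
If $Y$ is an isotropic log-concave random vector in $\R^n$, then
\[\bigl\|\E\bigl[\langle Y,u\rangle\,Y\otimes Y\bigr]\bigr\|_{\HS}^2\ls8\|u\|_2^2\qquad\hbox{for all }u\in\R^n.\]
\end{theorem}

Any absolute constant in place of $8$ would serve. The idea that such a bound controls the Hessian of the logarithmic Laplace transform in the Hilbert--Schmidt norm appears in \cite{LLV} under the name of strong self-concordance. We need an integrated form.

\begin{lemma}\label{spectrum}
Let $\mu$ be an isotropic log-concave probability measure and let $\Lambda(\xi)=\log\int e^{\langle\xi,x\rangle}d\mu(x)$. For every $v$ in the interior of $\{\Lambda<\infty\}$,
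\[\|\log\nabla^2\Lambda(v)\|_{\HS}^2\ls8\langle v,\nabla\Lambda(v)\rangle.\]
\end{lemma}

\noindent{\it Proof.} For $0\ls r\ls1$ let $X$ have law proportional to $e^{r\langle v,x\rangle}d\mu(x)$. Its covariance matrix is $A=A(r)=\nabla^2\Lambda(rv)$, and $Y=A^{-1/2}(X-\E X)$ is isotropic and log-concave. Differentiation in $r$ gives
\[A^{-1/2}A'A^{-1/2}=\E\bigl[\langle Y,A^{1/2}v\rangle\,Y\otimes Y\bigr].\]
Put $u(r)=\tr\bigl[(\log A)^2\bigr]$. Then $u(0)=0$ and, by Theorem \ref{third},
\[u'=2\tr\bigl(\log A\cdot A^{-1/2}A'A^{-1/2}\bigr)\ls2\sqrt u\,\sqrt{8\langle Av,v\rangle}.\]
Integrating and applying the Cauchy--Schwarz inequality, we get
$u(1)\ls8\int_0^1\langle A(r)v,v\rangle\,dr=8\langle v,\nabla\Lambda(v)\rangle$. \hfill$\Box$

\medskip

\noindent{\bf 2.3. Potentials}. The conclusion of Lemma \ref{spectrum} is invariant under the Legendre transform. This allows us to treat a body and its polar in the same way. We set $\omega_\Phi(v)=\langle v,\nabla\Phi(v)\rangle$.

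\begin{proposition}\label{potential}
For every $T\in\I$ there is a smooth function $\Phi:\R^n\to[0,\infty)$, with $\Phi(0)=0$ and positive definite Hessian, such that:

{\rm (a)} $\nabla\Phi(\R^n)\subseteq T$;

{\rm (b)} $\Phi^*(\delta y)\ls4n\delta$ for all $y\in T$ and $0\ls\delta\ls1/2$;

{\rm (c)} for every $v$, at most $\frac12\omega_\Phi(v)$ eigenvalues of $\nabla^2\Phi(v)$ lie outside $[e^{-4},e^4]$.
\end{proposition}

We call $\Phi$ a potential of $T$.

\smallskip

\noindent{\it Proof.} Let $K$ be isotropic and let $U$ be uniformly distributed in $K$.

For $T=K$ take $\Phi(\xi)=\log\E e^{\langle\xi,U\rangle}$. Its gradient is the barycenter of a probability measure on $K$, which gives (a). Property (c) follows from Lemma \ref{spectrum}. For $y\in K$, the inclusion $\delta y+(1-\delta)K\subseteq K$ and Jensen's inequality give
\[e^{\Phi(\xi)}\gr(1-\delta)^n\,\E e^{\langle\xi,\delta y+(1-\delta)U\rangle}\gr(1-\delta)^ne^{\langle\xi,\delta y\rangle}.\]
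Thus $\Phi^*(\delta y)\ls-n\log(1-\delta)$, and (b) follows.

For $T=K^\sharp$ let $\mu$ be the probability measure with density proportional to $e^{-m_n\|x\|_K}$. It is the law of $RU/m_n$, where $R$ is independent of $U$ and has density $r^ne^{-r}/n!$ on $(0,\infty)$. Since $\E R^2=m_n^2$, the measure $\mu$ is isotropic. Its logarithmic Laplace transform is
\begin{equation}\label{laplace}
\Lambda(\xi)=\log\E\bigl(1-\langle\xi,U\rangle/m_n\bigr)^{-(n+1)}\qquad\hbox{if }h_K(\xi)<m_n,
\end{equation}
that is, on the interior of $K^\sharp$. If $h_K(\xi)\gr m_n$, then the Lipschitz function $\langle\xi,x\rangle-m_n\|x\|_K$ is non-negative on a ray, and so $\Lambda(\xi)=\infty$. By Fatou's lemma $\Lambda$ tends to infinity at the boundary of $K^\sharp$. Hence $\nabla\Lambda$ is a diffeomorphism from the interior of $K^\sharp$ onto $\R^n$.

Take $\Phi=\Lambda^*$. Then $\nabla\Phi=(\nabla\Lambda)^{-1}$, so (a) holds. By (\ref{laplace}), $\Phi^*=\Lambda\ls-(n+1)\log(1-\delta)$ on $\delta K^\sharp$, which gives (b). Finally, if $v=\nabla\Lambda(\xi)$ then $\nabla^2\Phi(v)=(\nabla^2\Lambda(\xi))^{-1}$ and $\omega_\Phi(v)=\langle\xi,\nabla\Lambda(\xi)\rangle$. So (c) again follows from Lemma \ref{spectrum}. \hfill$\Box$

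\section{Proof of the reverse Brunn--Minkowski inequality}

There are three steps. We first add the potential of $T_1$, suitably rescaled, to the support function of $T_2$, and estimate the effect on the integral of the corresponding log-concave function. We then pass to level sets. Finally, we check that the result cannot be improved.

\medskip

\noindent{\bf 3.1. A functional inequality}.

\begin{proposition}\label{functional}
Let $T_1,T_2\in\I$, let $\Phi_1$ be a potential of $T_1$, and let $\|S\|_{\op}\ls1$. For $\sigma>0$ define
\[H(\xi)=h_{T_2}(\xi)+\frac{\sigma^2}2\|\xi\|_2^2+\Phi_1(\sigma S^t\xi).\]
Then $\int_{\R^n}e^{-H^*}\ls e^{C_0\sigma n}|T_2|$, where $C_0=\frac12(1+2e^4)^2$.
\end{proposition}

\noindent{\it Proof.} Fix $\eta>0$. Convolving $h_{T_2}$ with an even mollifier of small support, we find a smooth convex function $h$ with $h_{T_2}\ls h\ls h_{T_2}+\eta$. For $0\ls s\ls\sigma$ put
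\[H_s(\xi)=h(\xi)+\frac{\eta+s^2}2\|\xi\|_2^2+\Phi_1(sS^t\xi),\qquad\psi_s=H_s^*,\qquad F(s)=\log\int_{\R^n}e^{-\psi_s}.\]
Since $\nabla^2H_s\gr\eta I$, the function $\psi_s(z)$ is smooth in $(s,z)$, and $\xi=\nabla\psi_s(z)$ is the solution of $\nabla H_s(\xi)=z$. Uniformly in $s$, the vector $\xi$ grows at most linearly in $z$, and $\psi_s(z)\gr\|z\|_2-\max_{B_2^n}H_s$. This justifies differentiation under the integral sign below.

Fix $s\in(0,\sigma]$, and let $\E$ denote integration in $z$ against the probability density $e^{-\psi_s-F(s)}$. Let $\Phi_2$ be a potential of $T_2$. We consider the three finite quantities
\[E_0=\E\|s\xi\|_2^2,\qquad E_1=\E\,\omega_{\Phi_1}(sS^t\xi),\qquad E_2=\E\,\omega_{\Phi_2}(s\xi).\]
From $\partial_s\psi_s(z)=-(\partial_sH_s)(\xi)$ we get
\begin{equation}\label{derivative}
sF'(s)=E_0+E_1.
\end{equation}
We shall bound $E_2$ directly, then $E_0$ by $E_2$, and then $E_1$ by $E_0$.

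If $X(z)$ is a smooth vector field with at most linear growth and non-negative divergence, then integration by parts (with cut-off functions increasing to $1$) gives
\begin{equation}\label{parts}
\E\langle\xi,X\rangle=\E\operatorname{div}X.
\end{equation}
In particular $\E\langle\xi,z\rangle=n$. By convexity, $h_{T_2}(\xi)\ls H_s(\xi)\ls H_s(0)+\langle\xi,z\rangle\ls\eta+\langle\xi,z\rangle$. Property (a) of $\Phi_2$ now shows that
\begin{equation}\label{E2}
E_2\ls s\,\E h_{T_2}(\xi)\ls s(n+\eta).
\end{equation}

Next, set
\[J=s^2\nabla^2\psi_s(z),\qquad\tilde J=S^tJS,\qquad A_1=\nabla^2\Phi_1(sS^t\xi),\qquad A_2=\nabla^2\Phi_2(s\xi).\]
We apply (\ref{parts}) to the fields $s^2\xi$, $sS\nabla\Phi_1(sS^t\xi)$ and $s\nabla\Phi_2(s\xi)$. Their divergences are traces of products of two positive semidefinite matrices, and we obtain
\begin{equation}\label{traces}
E_0=\E\tr J,\qquad E_1=\E\tr(A_1\tilde J),\qquad E_2=\E\tr(A_2J).
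\end{equation}
Moreover $J^{-1}=s^{-2}\nabla^2H_s(\xi)\gr I+SA_1S^t$. Therefore $J\ls I$ and $\|J^{1/2}SA_1^{1/2}\|_{\op}\ls1$. The latter means that $A_1^{1/2}\tilde JA_1^{1/2}\ls I$.

In an orthonormal basis of eigenvectors of $A_2$, with eigenvalues $\lambda_j$, we have $0\ls J_{jj}\ls1$. By property (c),
\[\tr J\ls e^4\sum_j\lambda_jJ_{jj}+\#\{j:\lambda_j<e^{-4}\}\ls e^4\tr(A_2J)+\tfrac12\omega_{\Phi_2}(s\xi).\]
Taking expectations and using (\ref{traces}), we get
\begin{equation}\label{E0}
E_0\ls\bigl(e^4+\tfrac12\bigr)E_2.
\end{equation}
In an orthonormal basis of eigenvectors of $A_1$, with eigenvalues $\nu_j$, we have $0\ls\nu_j\tilde J_{jj}\ls1$. Also $\tr\tilde J\ls\tr J$, because $\|S\|_{\op}\ls1$. Using (c) once more,
\[\tr(A_1\tilde J)\ls e^4\tr\tilde J+\#\{j:\nu_j>e^4\}\ls e^4\tr J+\tfrac12\omega_{\Phi_1}(sS^t\xi).\]
Hence $E_1\ls e^4E_0+\frac12E_1$, that is,
\begin{equation}\label{E1}
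E_1\ls2e^4E_0.
\end{equation}

Combining (\ref{derivative}), (\ref{E2}), (\ref{E0}) and (\ref{E1}), we find $F'(s)\ls C_0(n+\eta)$. Since $H_\sigma\gr H$, we have $\psi_\sigma\ls H^*$. Also $\psi_0(z)\gr\operatorname{dist}(z,T_2)^2/(2\eta)-\eta$. It follows that
\[\int_{\R^n}e^{-H^*}\ls e^{F(\sigma)}\ls e^{C_0\sigma(n+\eta)+\eta}\int_{\R^n}e^{-\operatorname{dist}(z,T_2)^2/(2\eta)}\,dz.\]
The last integral tends to $|T_2|$ as $\eta\to0$. \hfill$\Box$

\medskip

\noindent{\bf 3.2. Back to convex bodies}. With $H$ as above, the definition of the Legendre transform gives
\begin{equation}\label{level}
H^*(x+\sigma u+\sigma Sy)\ls\tfrac12\|u\|_2^2+\Phi_1^*(y)\qquad\hbox{for }x\in T_2\hbox{ and }u,y\in\R^n.
\end{equation}

\noindent{\it Proof of Theorem \ref{main}.} Apply Proposition \ref{functional} to the map $S/\eps$, with $\sigma=2\sqrt\eps$. Let $\delta=\sqrt\eps/2$, so that $\sigma\delta=\eps$. By (\ref{level}) with $u=0$ and by property (b), we have $H^*\ls4n\delta$ on $T_2+S(T_1)$. Therefore
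\[|T_2+S(T_1)|\ls e^{4n\delta}\int_{\R^n}e^{-H^*}\ls e^{2(C_0+1)n\sqrt\eps}\,|T_2|.\]
Since $\eps\ls1$, this is the bound $1+C\sqrt\eps$. The bound $1+3n\eps$ is immediate, as $S(T_1)\subseteq3n\eps T_2$ by (\ref{radii}).

For the last assertion, translate both bodies so that they are centered, and apply to both a linear map which makes $L$ isotropic. Then $K=S(T_1)$, where $T_1$ is isotropic and $S=\Cov(K)^{1/2}$ has norm at most $\eps$. \hfill$\Box$

\medskip

\noindent{\it Proof of Theorem \ref{consequences}.} (i) Write $K=aT_1$ and $L=bT_2$, where we may assume $0<a\ls b$. Theorem \ref{main} with $S=(a/b)I$ gives
\[|K+L|^{1/n}\ls|L|^{1/n}+C\sqrt{ab}\,|T_2|^{1/n}.\]
By (\ref{volumes}), the last term is of the order of $(|K||L|)^{1/2n}$.

(ii) Mixed volumes are non-negative, so for $0<\eps\ls1$ we have
\[\binom nk\eps^kV(K[k],L[n-k])\ls|L+\eps K|\ls e^{Cn\sqrt\eps}|L|.\]
Choose $\eps=(k/n)^2$ and use $(n/k)^k\ls\binom nk$.

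(iii) Take $T_2=T$ and $\sigma=\eps^{2/3}$. Use (\ref{level}) with $y=0$ and $\|u\|_2\ls\eps^{1/3}\sqrt n$. Since $\Phi_1^*(0)=0$, we get $H^*\ls n\eps^{2/3}/2$ on $T+\eps D$, and Proposition \ref{functional} applies. \hfill$\Box$

\medskip

\noindent{\bf 3.3. Optimality}. Let $Q=[-\sqrt3,\sqrt3]^n$ and $P=(m_n/\sqrt2)B_1^n$ be the isotropic cube and cross-polytope.

\begin{proposition}\label{optimal}
For any $S_1,S_2\in SL(n)$ there is $U\in O(n)$ such that
\[|S_1Q+\eps US_2P|^{1/n}\gr\bigl(1+c\min\{\sqrt\eps,n\eps\}\bigr)|Q|^{1/n}\qquad\hbox{for all }0<\eps\ls1.\]
If $S_1=S_2=I$, one can take $U=I$.
\end{proposition}

\noindent{\it Proof.} Write $S_i=U_iR_i$, with $U_i$ orthogonal and $R_i$ upper triangular with positive diagonal, and take $U=U_1U_2^{-1}$. The volume in question is $|Q+\eps RP|$, where $R=R_1^{-1}R_2$ is triangular and $\prod_iR_{ii}=1$.

For $\tau\subseteq\{1,\ldots,n\}$ let $\pi_\tau$ be the projection onto $\R^\tau$. Adding the edges of $Q$ one at a time, we see that every convex body $L$ satisfies
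\begin{equation}\label{cube}
\frac{|Q+L|}{|Q|}=\sum_\tau(2\sqrt3)^{-\#\tau}\,|\pi_\tau L|,
\end{equation}
where the empty set contributes $1$. If $\#\tau=k$, then
\[|\pi_\tau RP|\gr|\pi_\tau R(P\cap\R^\tau)|=\frac{(\sqrt2\,m_n)^k}{k!}\prod_{i\in\tau}R_{ii}.\]
By the arithmetic--geometric means inequality, $\sum_{\#\tau=k}\prod_{i\in\tau}R_{ii}\gr\binom nk$. So, for every $1\ls k\ls n$,
\[\frac{|Q+\eps RP|}{|Q|}\gr1+\binom nk\frac{(\eps n/3)^k}{k!}\gr1+\Bigl(\frac{\eps n^2}{3k^2}\Bigr)^k.\]
If $n\sqrt\eps<3$, take $k=1$; the right hand side is at least $e^{\eps n^2/12}$. Otherwise take $k=\lfloor n\sqrt\eps/3\rfloor$; it is then at least $3^k\gr e^{n\sqrt\eps/6}$. \hfill$\Box$

\medskip

Formula (\ref{cube}) also gives $|Q+\eps D|/|Q|\gr\bigl(c\eps(n/k)^{3/2}\bigr)^k$. Choosing $k$ to be a small multiple of $\eps^{2/3}n$, we see that Theorem \ref{consequences}(iii) is optimal when $\eps\gr Cn^{-3/2}$.

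\section{Regular $M$-ellipsoids and the Gaussian measure of dilates}

We now prove Theorem \ref{regular}. The comparison of a localization martingale with Brownian motion goes back to \cite{EL} and \cite{BK}. The reduction to widths of truncated bodies, and the use of a second martingale for the polar body, are due to Paouris and Pathak \cite{PP}. They localize a conditioned Gaussian measure and exploit its uniform log-concavity. We have to localize the uniform measure on $K$, and we use instead moment estimates in Schatten norms for Eldan's original process.

\medskip

\noindent{\bf 4.1. Two martingales}. Let $K$ be isotropic and let $W_t$ be a standard Brownian motion in $\R^n$. Eldan's process \cite[Section 2]{El} is the family of probability densities
\[p_t(x)\propto\exp\bigl(\langle\theta_t,x\rangle-\tfrac12\langle M_tx,x\rangle\bigr){\bf 1}_K(x),\]
with barycenters $a_t$ and covariance matrices $A_t$, determined by $\theta_0=0$, $M_0=0$ and
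\[d\theta_t=A_t^{-1/2}dW_t+A_t^{-1}a_t\,dt,\qquad dM_t=A_t^{-1}dt.\]
It is defined for all $t\gr0$ and satisfies
\begin{equation}\label{sde}
da_t=A_t^{1/2}dW_t,\qquad dA_t=\sum_{j=1}^nA_t^{1/2}\Theta_jA_t^{1/2}\,dW_{t,j}-A_t\,dt.
\end{equation}
Here $\Theta_j=\int y_j\,y\otimes y\;p_t(x)\,dx$, with $y=A_t^{-1/2}(x-a_t)$. The third moment tensor is symmetric, so Theorem \ref{third} says precisely that $\sum_j\Theta_j^2\ls8I$.

Our second process is $b_t=\theta_t-M_ta_t$, for which
\begin{equation}\label{sde2}
db_t=\bigl(A_t^{-1/2}-M_tA_t^{1/2}\bigr)dW_t.
\end{equation}
For a random matrix $X$ put $[X]_p=\bigl(\frac1n\E\tr (X^tX)^{p/2}\bigr)^{1/p}$. These norms obey the triangle and H\"older inequalities.

\begin{lemma}\label{schatten}
There is an absolute constant $c_0\in(0,1)$ such that, for every integer $p\gr2$ and all $t\ls c_0/p$,
\[\bigl[A_t^{1/2}-I\bigr]_p\ls\tfrac18\qquad\hbox{and}\qquad\bigl[A_t^{-1/2}-M_tA_t^{1/2}-I\bigr]_p\ls\tfrac18.\]
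\end{lemma}

\noindent{\it Proof.} Let $q\gr1$ be an integer. Diagonalizing $A$, one sees that $\tr(A^l\Theta A^{q-l}\Theta)\ls\tr(A^q\Theta^2)$ whenever $A>0$, $\Theta$ is symmetric and $0\ls l\ls q$. By It\^o's formula, the drift of $\tr A_t^q$ is therefore at most
\[\frac q2\sum_j\sum_{l=1}^{q-1}\tr\bigl(A_t^l\Theta_jA_t^{q-l}\Theta_j\bigr)\ls4q(q-1)\tr A_t^q.\]
The inverse matrix satisfies
\[dA_t^{-1}=-\sum_jA_t^{-1/2}\Theta_jA_t^{-1/2}\,dW_{t,j}+A_t^{-1/2}\Bigl(I+\sum_j\Theta_j^2\Bigr)A_t^{-1/2}dt.\]
In the same way, the drift of $\tr A_t^{-q}$ is at most $(9q+4q(q-1))\tr A_t^{-q}$. Hence $e^{-9q^2t}\tr A_t^{\pm q}$ is a non-negative local supermartingale, and
\begin{equation}\label{moments}
[A_t^{\pm1}]_q\ls e^{9qt}.
\end{equation}

Let $\beta=33/32$, and fix an integer $r$ with $\beta^{1-r}\ls1/128$. Distinguishing whether or not $\lambda\in[1/\beta,\beta]$, we check that
\[|\lambda^{\pm1/2}-1|\ls\tfrac1{32}+\beta^{1-r}(\lambda^r+\lambda^{-r})\qquad\hbox{for all }\lambda>0.\]
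So (\ref{moments}) with $q=rp$ gives $[A_t^{\pm1/2}-I]_p\ls\frac1{32}+\frac1{64}e^{9r^2pt}$. Also,
\[[M_tA_t^{1/2}]_p\ls\int_0^t[A_s^{-1}]_{2p}\,[A_t]_p^{1/2}\,ds\ls te^{23pt}.\]
Both bounds are at most $1/16$ when $pt$ is smaller than a suitable absolute constant. \hfill$\Box$

\begin{proposition}\label{width}
For all $T\in\I$, $x\in T$ and $\rho\gr1$,
\[w\bigl((T-x)\cap\rho D\bigr)\ls Cn\sqrt{\log(2\rho)}.\]
\end{proposition}

\noindent{\it Proof.} Let $p=\lceil\log_2\rho\rceil+2$ and $\tau=c_0/p$. Put $Z_t=a_t$ if $T=K^\sharp$, and $Z_t=b_t$ if $T=K$. In both cases $Z_t=\int_0^t\Gamma_sdW_s$ with $[\Gamma_s-I]_p\ls1/8$ for $s\ls\tau$. In particular $Z$ is a square integrable martingale on $[0,\tau]$. We claim that
\begin{equation}\label{support}
\E h_T(Z_\tau)\ls3n.
\end{equation}
For $T=K^\sharp$ this holds because $a_\tau\in K$ and $m_n\ls3n$. For $T=K$, note that if $y\in K$ then the field $(z-y)p_t(z)$ has non-negative outward flux through the boundary of $K$. Thus
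\[0\ls n+\int_K\langle z-y,\theta_t-M_tz\rangle\,p_t(z)\,dz=n+\langle a_t-y,b_t\rangle-\tr(M_tA_t).\]
It follows that $h_K(b_\tau)\ls n+\langle a_\tau,b_\tau\rangle$. By (\ref{sde}) and (\ref{sde2}),
\[\E\langle a_\tau,b_\tau\rangle=\int_0^\tau\bigl(n-\E\tr(M_sA_s)\bigr)\,ds\ls n,\]
and (\ref{support}) is proved.

Let $\Gamma''_s$ be the part of the singular value decomposition of $\Gamma_s-I$ that corresponds to singular values larger than $1/2$. Put $\Gamma'_s=\Gamma_s-\Gamma''_s$. Then $\|\Gamma_s'-I\|_{\op}\ls1/2$, so $\Gamma'_s(\Gamma'_s)^t\gr I/4$. Moreover,
\[\E\|\Gamma_s''\|_{\HS}^2\ls2^{p-2}n\,[\Gamma_s-I]_p^p\ls4^{-p}n.\]
Write $Z=Z'+Z''$ accordingly, so that $\E\|Z_\tau''\|_2\ls2^{-p}\sqrt{\tau n}$.

Let $L=(T-x)\cap\rho D$ and $u(t,z)=\E h_L(z+\frac12\sqrt{\tau-t}\,G)$. This function is convex and Lipschitz in $z$, and $\partial_tu+\frac18\Delta u=0$ for $t<\tau$. By It\^o's formula, $u(t,Z'_t)$ is a submartingale. Using $\E Z_\tau=0$ and (\ref{support}), we get
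\[\frac{\sqrt\tau}2\,w(L)\ls\E h_L(Z'_\tau)\ls\E h_{T-x}(Z_\tau)+\rho\sqrt n\,\E\|Z''_\tau\|_2\ls3n+2^{-p}\rho n\sqrt\tau.\]
The choice of $p$ and $\tau$ gives the result. \hfill$\Box$

\medskip

\noindent{\bf 4.2. Covering numbers}. For $T\in\I$ put $\widehat T=n(T-T)^\circ$. This is a symmetric body. It is contained in $K^\sharp$ when $T=K$, and in $K$ when $T=K^\sharp$. Hence (\ref{entropy}) follows from the next statement.

\begin{proposition}\label{covering}
Let $T\in\I$ and $t\gr1$. Then $\log N(T,tD)$ and $\log N(D,t\widehat T)$ are at most $Cn\log(2t)/t^2$, and
\begin{equation}\label{difference}
w\bigl((T-T)\cap tD\bigr)\ls Cn\sqrt{\log(2t)}.
\end{equation}
\end{proposition}

\noindent{\it Proof.} Let $\overline N(t)$ be the least number of balls $x+tD$, with $x\in T$, that cover $T$. Then
\[\overline N(t)\ls\overline N(2t)\,\sup_{x\in T}N\bigl((T-x)\cap2tD,\tfrac t2D\bigr).\]
By (\ref{sudakov}) and Proposition \ref{width}, the logarithm of the last factor is at most $Cn\log(2t)/t^2$. We sum over the scales $t,2t,4t,\ldots$, noting that $\overline N=1$ at large scales, and obtain $\log\overline N(t)\ls Cn\log(2t)/t^2$.

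Let $x_i$ be the centers of such a covering, and put $L_i=(T-x_i)\cap2tD$. Then $(T-T)\cap tD\subseteq\bigcup_i(L_i-L_i)$. Each function $h_{L_i-L_i}$ is $4t\sqrt n$-Lipschitz and has Gaussian mean $2w(L_i)$. By Gaussian concentration,
\[w\bigl((T-T)\cap tD\bigr)\ls2\max_iw(L_i)+4t\sqrt n\,\sqrt{2\log\overline N(t)},\]
which proves (\ref{difference}).

For the dual estimate we use an iteration of the kind introduced in \cite{TJ}. Since $nD^\circ=D$, for every $\rho>0$ we have
\begin{equation}\label{polar}
n\bigl((T-T)\cap\rho D\bigr)^\circ\subseteq\widehat T+\rho^{-1}D.
\end{equation}
Take $\rho=2t$. Then (\ref{sudakov}) and (\ref{difference}) give $\log N(D,\frac t2\widehat T+\frac14D)\ls Cn\log(2t)/t^2$. On the other hand,
\[N(D,t\widehat T)\ls N\bigl(D,\tfrac t2\widehat T+\tfrac14D\bigr)\,N\bigl(\tfrac14D,\tfrac t2\widehat T\bigr)=N\bigl(D,\tfrac t2\widehat T+\tfrac14D\bigr)\,N(D,2t\widehat T).\]
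Summing over dyadic scales as before completes the proof. \hfill$\Box$

\medskip

\noindent{\bf 4.3. The Gaussian measure of dilates}. To finish the proof of Theorem \ref{regular}, we show that $\gamma_n(t\widehat T)\gr\exp(-Cne^{-ct^2})$ for all $T\in\I$ and $t\gr1$.

Let $\rho\gr1$ and $\lambda=C_1\sqrt{\log(2\rho)}$, with $C_1$ large. By (\ref{difference}), Markov's inequality and (\ref{polar}), the set $\lambda(\widehat T+\rho^{-1}D)$ has Gaussian measure at least $1/2$. It is covered by $N(D,\rho\widehat T)$ translates of $2\lambda\widehat T$. By Anderson's inequality, none of these has larger measure than $2\lambda\widehat T$ itself. Proposition \ref{covering} then gives $\gamma_n(2\lambda\widehat T)\gr\frac12e^{-Cn/\rho}$. In other words, there is an absolute constant $t_0\gr1$ such that
\[\gamma_n(t\widehat T)\gr\tfrac12\exp\bigl(-Cne^{-c_1t^2}\bigr)\qquad\hbox{for }t\gr t_0.\]

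Fix a small $c\ls c_1$ and let $t\gr t_0$. If $ne^{-ct^2}\gr1$, the factor $\frac12$ is absorbed by increasing $C$. Suppose instead that $t^2>c^{-1}\log n$. By (\ref{radii}) we have $T-T\subseteq6\sqrt n\,D$. So the norm $\|\cdot\|_{\widehat T}=h_{T-T}/n$ is $6$-Lipschitz, and by (\ref{difference}) its Gaussian mean is at most $C\sqrt{\log(12n)}$. This mean is at most $t/2$ if $c$ is small enough and $t_0$ is large enough. Gaussian concentration gives
\[\gamma_n(t\widehat T)\gr1-e^{-t^2/288}\gr\exp\bigl(-2e^{-t^2/288}\bigr),\]
which suffices. Finally, for $1\ls t\ls t_0$ we use $\gamma_n(t\widehat T)\gr t_0^{-n}\gamma_n(t_0\widehat T)$. This proves (\ref{gaussian}). \hfill$\Box$

\end{document}
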